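\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\mathrm{End}_d^k}
\newcommand{\na}{\mathrm{na}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diff}{\operatorname{diff}}
\renewcommand{\setminus}{\smallsetminus}

\title{Limits of Equilibrium Measures in Every Dimension}
\author{Claude}
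\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Along any divergent sequence of degree $d$ endomorphisms of $\PP^k(\C)$, every weak limit of the measures of maximal entropy is carried by countably many algebraic hypersurfaces. For $k=1$ this is the atomicity theorem of DeMarco and Faber. We also locate the mass. If $k+d\geq 5$, the base locus of the limit of the $n$th iterates carries all but $C(1-d^{-k})^n$ of it, where $C$ depends only on $k$ and $d$, and this rate is optimal. The proof rests on an inequality for the distribution of the Green function under the equilibrium measure, uniform over all endomorphisms of degree $d$. For arbitrary invariant measures, and for all $k$ and $d$, we prove a sharp inequality between entropy and the part of the limiting mass that lies on no hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_j:\PP^k\to\PP^k$ be holomorphic maps of a fixed algebraic degree $d\geq 2$, and suppose that they leave every compact subset of the space $\End$ of all such maps. Each $f\in\End$ has a unique measure of maximal entropy $\mu_f$, its equilibrium measure, which charges no proper algebraic subset \cite{BD, DS}. In this article we show that every weak limit of the measures $\mu_{f_j}$ is carried by proper algebraic subsets, and we determine how quickly these subsets exhaust its mass.

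The case $k=1$ has been studied closely. DeMarco computed the limit when $f_j$ tends to a boundary point at which iteration is well defined \cite{DeM}. DeMarco and Faber proved that every weak limit is purely atomic \cite[Theorem~A]{DF}. They also proved that the limit is unique along a meromorphic 1-parameter family, where it is the residual measure of a non-Archimedean equilibrium measure \cite[Theorem~B]{DF}; see \cite{Ok1} for a complement to the proof. Kiwi and Nie showed that the limit is determined by the limits of the iterates of $f_j$ \cite{KN}. Favre and Gong obtained convergence in a hybrid space for sequences \cite{FG}, and Okuyama has related this to convergence on the sphere \cite{Ok2}.

For $k\geq 2$, Favre proved hybrid convergence along meromorphic families, and deferred a generalization of the DeMarco--Faber theorem to later work \cite{Fa}. Limits need not be atomic in this setting. The equilibrium measure of
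\[
(z_1,\dots,z_k)\mapsto (z_1^d,\dots,z_{k-1}^d,\;t^{1-d}z_k^d)
\]
converges as $t\to0$ to Haar measure on a real torus of dimension $k-1$ in the hyperplane $z_k=0$, and this limit charges no subvariety of codimension two. So atoms must be replaced by hypersurfaces.

We compactify $\End$ by the projective space of nonzero $(k+1)$-tuples $\Phi$ of forms of degree $d$. The \textbf{base locus} of $\Phi$ is the set of common zeros of these forms in $\PP^k$. After passing to a subsequence, we may assume that for each $n\geq1$ the iterates $f_j^n$ converge to a tuple $\Phi_n$ of forms of degree $d^n$. Write $I_n$ for the base locus of $\Phi_n$. It lies in a hypersurface of degree $d^n$.

\begin{thmA}
Suppose that $f_j$ diverges in $\End$ and that $\mu_{f_j}\to\mu$ weakly. Then $\mu$ is carried by a countable union of algebraic hypersurfaces. More precisely, if $k+d\geq5$, then
\[
\mu(\PP^k\setminus I_n)\leq C\,(1-d^{-k})^n\qquad(n\geq1),
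\]
where $C$ depends only on $k$ and $d$. If $k+d\leq 4$, the same bound holds with $(1-d^{-2k})^{1/2}$ in place of $1-d^{-k}$. For all $k$ and $d$ there is a sequence with $\mu(\PP^k\setminus I_n)=(1-d^{-k})^n$ for every $n$.
\end{thmA}

\begin{remark}
The condition $k+d\geq5$ omits three pairs $(k,d)$. For $(1,2)$ the rate $(1-d^{-k})^n$ is false; see \S\ref{examples}. For $(1,3)$ and $(2,2)$ we do not decide whether it holds.
\end{remark}

\begin{remark}
If infinitely many of the sets $I_n$ are finite, as is automatic for $k=1$, then $\mu$ is purely atomic. Under this hypothesis the uniqueness theorem \cite[Theorem~B]{DF} also extends to every dimension (Corollary~\ref{families}).
\end{remark}

Theorem~A is the limiting form of an inequality for a single map. Let $\omega$ be the Fubini--Study form, of mass one. The Green current of $f$ is $T=\omega+dd^cg_f$ for a continuous function $g_f$, and $\mu_f=T^k$. We normalize $g_f$ by $\max g_f=0$ and put $M(f)=-\min g_f$. The number $M(f)$ tends to infinity when $f$ diverges in $\End$.

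\begin{thmB}
Suppose that $k+d\geq5$, and define $\beta>0$ by $d^{-\beta}=1-d^{-k}$. There is a constant $C=C(k,d)$ such that
\[
\mu_f\{g_f\geq -s\}\leq C\left(\frac{s}{M(f)}\right)^{\beta}
\]
for all $f\in\End$ and all $s\geq1$. The exponent $\beta$ cannot be increased.
\end{thmB}

Our third result drops the assumption that the measures have maximal entropy. Define the \textbf{diffuse mass} of a probability measure $\nu$ on $\PP^k$ by
\[
\diff(\nu)=\inf\{\nu(\PP^k\setminus H): H\text{ an algebraic hypersurface}\}.
\]
It vanishes exactly when $\nu$ is carried by countably many hypersurfaces. For $k=1$ it is the mass of the non-atomic part of $\nu$.

\begin{thmC}
Let $k\geq1$ and $d\geq2$. Suppose that $f_j$ diverges in $\End$, that $\nu_j$ is an $f_j$-invariant probability measure, and that $\nu_j\to\nu$ weakly. Then
\[
\limsup_{j\to\infty}h_{\nu_j}(f_j)\leq(1-\diff(\nu))\log d^k+\diff(\nu)\log(d^k-1).
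\]
Equality occurs for every value of $\diff(\nu)$ in $[0,1]$.
\end{thmC}

Thus, already on the Riemann sphere, the limit is purely atomic as soon as the entropies tend to $\log d$, and it has an atom as soon as their upper limit exceeds $\log(d-1)$. The inequality has the shape of the bounds relating entropy to escape of mass in homogeneous dynamics; see for example \cite{EKP}.

Most of the work lies in Theorem~B. The guiding picture comes from \cite[\S4]{DF}: along the orbit of the Gauss point in the Berkovich line, either the local degree drops often, or the orbit is totally ramified and runs off at exponential speed. Fully ramified times play a similar role in \cite{KN}. Those arguments use the geometry of trees. We replace it by pluripotential theory on $\PP^k(\C)$, in three steps.

\medskip\noindent
{\bf Step 1. Clusters.}
In Section~\ref{Sec: clusters} we introduce clusters, which are sets on which every $T$-plurisubharmonic function is nearly constant in measure. They take the place of Berkovich points. The set $\{g_f\geq-s\}$ and its forward images are clusters. We show that the same near-constancy holds with respect to $\mu_f$ (Proposition~\ref{concentration}). The proof uses an envelope, in the manner of Guedj and Lu \cite{GL}.

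\medskip\noindent
{\bf Step 2. Multiplicities.}
In Section~\ref{Sec: mult} we attach to a cluster an integer between $1$ and $d^k$. A small multiplicity makes the mass of the cluster small compared with that of its image. Large multiplicities force $f$ to expand the distance between clusters. Here we use the contraction of the transfer operator on differences of quasi-plurisubharmonic functions, a method of Dinh and Sibony \cite{DS}.

\medskip\noindent
{\bf Step 3. Escape.}
If the product of $n$ successive multiplicities is much larger than $(d^k-1)^n$, we show that the last cluster has escaped so far that its own mass is small enough to cancel the excess. This is done in Section~\ref{Sec: escape}, and it proves the inequality of Theorem~B.

\medskip
Section~\ref{Sec: limits} contains the proof of Theorem~A and the examples that show optimality. Theorem~C is proved in Section~\ref{Sec: entropy} by a separate recurrence argument.

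\section{Clusters: pluripotential-theoretic arguments}
\label{Sec: clusters}

In this section we fix $f\in\End$ and carry out Step~1. We write $g=g_f$ and $\mu=\mu_f$, and we set
\[
N=d^k,\qquad \lambda=1-\frac1N.
\]
Throughout the article, $C$ denotes a positive constant that depends only on $k$ and $d$ and may change from line to line. The integral of a function $u$ against a measure $\nu$ is written $\nu(u)$.

\subsection{Two classes of functions}
The transfer operator is
\[
\Lambda u(y)=\frac1N\sum_{f(x)=y}u(x).
\]
Here and below, fibers are counted with multiplicity. We have $f^*T=d\cdot T$, and $\mu(\Lambda u)=\mu(u)$ for every bounded Borel function $u$; see \cite{DS}.

Let $\cP$ be the set of continuous real functions $v$ on $\PP^k$ that are $T$-psh, meaning that $T+dd^cv\geq0$. It is convex, contains $0$ and $-g$, and is stable under maxima, addition of constants, and $v\mapsto d^{-1}v\circ f$. Let
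\[
\cQ=\{v_1-v_2: v_1,v_2\in\cP\}.
\]
Then $\cP\subset\cQ=-\cQ$. Since $\max(v_1-v_2,a)=\max(v_1,v_2+a)-v_2$, the class $\cQ$ is stable under taking the maximum or minimum with a constant $a$.

\begin{lem}\label{operations}
If $v\in\cP$, then the following functions belong to $\cP$:
\[
d\cdot\Lambda v,\qquad v^\sharp(y):=d\cdot\max_{f(x)=y}v(x),\qquad v^\flat:=\frac{N(\Lambda v)\circ f-v}{N-1}.
\]
In particular, if $u\in\cQ$, then $d\cdot\Lambda u$ and $(\Lambda u)\circ f$ belong to $\cQ$.
\end{lem}

\begin{proof}
The three functions are continuous because the fibers of $f$ vary continuously. If $\tau$ is a local inverse branch of $f$, then $T=d\cdot\tau^*T$, so $d\cdot v\circ\tau$ and $v\circ\tau\circ f$ are $T$-psh. Outside a hypersurface, the first two functions are locally the mean and the maximum of $N$ functions $d\cdot v\circ\tau$, and the third is locally the mean of $N-1$ functions $v\circ\tau\circ f$. Since $T$ has continuous local potentials, the hypersurface is removable.
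\end{proof}

We use two standard facts \cite{GZ, GLZ}. They are usually stated for $\omega$, and they pass to $T$ on adding $g$ to all functions.
\begin{itemize}
\item \emph{Envelopes.} If $h$ is continuous, the largest $T$-psh function $\psi\leq h$ is continuous, and the probability measure $(T+dd^c\psi)^k$ is carried by $\{\psi=h\}$.
\item \emph{Comparison principle.} If $\varphi\in\cP$, then $\mu\{\varphi<0\}\leq(T+dd^c\varphi)^k\{\varphi<0\}$.
\end{itemize}

\subsection{Concentration on a cluster}
Let $s>0$. An \textbf{$s$-cluster} is a pair $(E,\nu)$, where $E\subset\PP^k$ is compact and $\nu$ is a probability measure carried by $E$, such that
\[
\max_Ev\leq\nu(v)+s\qquad\text{for all }v\in\cP.
\]
Applying this to $d^{-1}v\circ f$ shows that $(f(E),f_*\nu)$ is then a $ds$-cluster.

\begin{prop}\label{concentration}
Let $(E,\nu)$ be an $s$-cluster. For all $v\in\cP$ and $a>0$,
\[
\mu\big(E\cap\{v<\nu(v)-a\}\big)\leq\frac{ks}{a}.
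\]
\end{prop}

\begin{proof}
Put $\eta=s/a$, and let $\psi\in\cP$ be the largest $T$-psh function below $-\eta v$. The function $\varphi=(\psi+\eta v)/(1+\eta)$ belongs to $\cP$. Its Monge--Amp\`ere measure dominates $(1+\eta)^{-k}(T+dd^c\psi)^k$, which is carried by $\{\varphi=0\}$. The comparison principle gives
\[
\mu\{\varphi<0\}\leq1-(1+\eta)^{-k}\leq k\eta.
\]
On $E$ we have $\psi\leq\nu(\psi)+s\leq-\eta\,(\nu(v)-a)$. Hence $\varphi<0$ on $E\cap\{v<\nu(v)-a\}$.
\end{proof}

\begin{cor}\label{Q concentration}
Let $(E,\nu)$ be an $s$-cluster and let $u\in\cQ$.
\begin{enumerate}
\item We have $\nu(|u-\nu(u)|)\leq4s$. In particular, if $\nu\{u\leq b\}\geq1/2$, then $\nu(u)\leq b+8s$.
\item For all $a>0$, we have $\mu\big(E\cap\{u>\nu(u)+a\}\big)\leq2ks/a$.
\end{enumerate}
\end{cor}

\begin{proof}
For $v\in\cP$, the function $v-\nu(v)$ has mean zero and is at most $s$ on $E$, so its norm in $L^1(\nu)$ is at most $2s$. This gives (1). For (2), write $u=v_1-v_2$. We may assume that $a\geq2s$. Then $v_1\leq\nu(v_1)+a/2$ on $E$, so the set in question lies in $E\cap\{v_2<\nu(v_2)-a/2\}$.
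\end{proof}

\subsection{Depth and distance}
For probability measures $\nu$ and $\nu'$, define the \textbf{depth} and the \textbf{distance} by
\[
m(\nu)=\sup_{v\in\cP}\big(\max v-\nu(v)\big),\qquad D(\nu,\nu')=\sup_{u\in\cQ}\big(\nu(u)-\nu'(u)\big).
\]
A maximum with no subscript is taken over $\PP^k$. We only use measures of finite depth. This condition is preserved by $f_*$, since $m(f_*\nu)\leq d\cdot m(\nu)$. On such measures $D$ is a pseudometric, and
\begin{equation}\label{triangle}
|m(\nu)-m(\nu')|\leq D(\nu,\nu')\leq m(\nu)+m(\nu').
\end{equation}
The first inequality holds because $\cP\subset\cQ$. For the second, write $u=v_1-v_2$ and add constants so that $\max v_1=\max v_2=0$.

\begin{cor}\label{global}
Let $\nu$ have finite depth, and let $v\in\cP$ satisfy $\max v=0$. Then
\[
\mu\{v\leq-a\}\leq\frac{(k+1)\,m(\nu)}{a}\qquad(a>0).
\]
\end{cor}

\begin{proof}
For any $s>m(\nu)$, the pair $(\PP^k,\nu)$ is an $s$-cluster and $\nu(v)>-s$. If $a\geq(k+1)s$, Proposition~\ref{concentration} bounds the left side by $ks/(a-s)\leq(k+1)s/a$. For smaller $a$ the bound $(k+1)s/a$ is trivial. Let $s$ decrease to $m(\nu)$.
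\end{proof}

\section{The multiplicity of a cluster}
\label{Sec: mult}

We now carry out Step~2. Let $(E,\nu)$ be an $s$-cluster, and fix a scale $\rho\geq s$. For $v\in\cP$ and $x\in E$, put
\[
n_v(x)=\#\big\{x'\in f^{-1}(f(x)): v(x')<\max_Ev+\rho\big\}\in\{1,\dots,N\}.
\]
The \textbf{multiplicity} of the cluster at scale $\rho$ is the least integer $\delta$ such that $\nu\{n_v\leq\delta\}\geq1/2$ for some $v\in\cP$. By minimality,
\begin{equation}\label{minimal}
\nu\{n_v\geq\delta\}>1/2\qquad\text{for every }v\in\cP.
\end{equation}
We call $\theta=\delta/N$ the \textbf{relative multiplicity}. Note that either $\theta\leq\lambda$ or $\theta=1$.

\subsection{Multiplicity and mass}

\begin{prop}[Mass Estimate]\label{mass}
With the notation above,
\[
\mu(E)\leq\theta\,\mu(f(E))+8\left(\frac{ks}{\rho}\,\mu(f(E))\right)^{1/2}.
\]
\end{prop}

\begin{proof}
Choose $v\in\cP$ with $\max_Ev=0$ and $\nu\{n_v\leq\delta\}\geq1/2$, and set
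\[
\chi=\rho^{-1}\big(\max(v,\rho)-\max(v,0)\big).
\]
Then $0\leq\chi\leq1$, with $\chi=1$ on $E$ and $\chi=0$ on $\{v\geq\rho\}$. Hence $\Lambda\chi(f(x))\leq n_v(x)/N$ for $x\in E$. The function $u=d\rho\,\Lambda\chi$ belongs to $\cQ$. We apply Corollary~\ref{Q concentration} to it on the $ds$-cluster $(f(E),f_*\nu)$. Part~(1) gives $f_*\nu(u)\leq d\rho\theta+8ds$. Part~(2) then gives
\[
\mu\big(f(E)\cap\{\Lambda\chi>\theta+t\}\big)\leq\frac{16ks}{\rho t}
\]
when $\rho t\geq16s$, and this bound is trivial for smaller $t>0$. Since $\Lambda1_E$ vanishes off $f(E)$,
\[
\mu(E)=\mu(\Lambda1_E)\leq\int_{f(E)}\Lambda\chi\,d\mu\leq\theta\,\mu(f(E))+\int_0^1\min\Big(\mu(f(E)),\frac{16ks}{\rho t}\Big)\,dt.
\]
Bound the minimum by the geometric mean and integrate.
\end{proof}

\subsection{Multiplicity and expansion}
The next lemma says that a fraction $\theta$ of a typical fiber over $f(E)$ looks like the cluster itself to functions in $\cQ$.

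\begin{lem}\label{fiber}
For every $u\in\cQ$,
\[
f_*\nu(\Lambda u)\leq\theta\,\nu(u)+(1-\theta)\max u+C\rho.
\]
\end{lem}

\begin{proof}
Write $u=v_1-v_2$, and put $v_3=v_2^\flat\in\cP$. The function $v_2+(N-1)v_3$ is constant on fibers, so
\begin{equation}\label{swap}
u(x')-u(x)=v_1(x')-v_1(x)+(N-1)\big(v_3(x')-v_3(x)\big)\qquad\text{if }f(x')=f(x).
\end{equation}
Let $v=\max(v_1-\max_Ev_1,\;v_3-\max_Ev_3)$, so that $\max_E v=0$.

The four functions $v_1$, $v_3$, $u$ and $(\Lambda u)\circ f$ lie in $\cQ$. By Corollary~\ref{Q concentration}(1) and Markov's inequality, they are all within $32s$ of their $\nu$-means on a set of $\nu$-measure at least $1/2$. By \eqref{minimal}, this set contains a point $x\in E$ with $n_v(x)\geq\delta$. At each of the points $x'$ counted by $n_v(x)$ we have
\[
v_i(x')<\max_Ev_i+\rho\leq\nu(v_i)+2\rho\leq v_i(x)+34\rho\qquad(i=1,3).
\]
Now \eqref{swap} gives $u(x')\leq\nu(u)+C\rho$. We use this bound at $\delta$ points of the fiber, and the bound $\max u$ at the others, to get
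\[
\Lambda u(f(x))\leq\theta\,\nu(u)+(1-\theta)\max u+C\rho.
\]
Finally, $f_*\nu(\Lambda u)\leq\Lambda u(f(x))+32s$ by the choice of $x$.
\end{proof}

\begin{prop}[Expansion]\label{expansion}
Let $(E_1,\nu_1)$ and $(E_2,\nu_2)$ be $\rho$-clusters of finite depth, with relative multiplicities $\theta_1$ and $\theta_2$ at scale $\rho$.
\begin{enumerate}
\item We have $D(f_*\nu_1,f_*\nu_2)\geq d\,(\theta_1+\theta_2-1)\,D(\nu_1,\nu_2)-C\rho$.
\item If $\theta_1=1$, then $m(f_*\nu_1)\geq d\cdot m(\nu_1)-C\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), we may assume that $\theta_1+\theta_2>1$. Take $u\in\cQ$ with $a=\nu_1(u)\leq\nu_2(u)=b$, and let $\tilde u=\min(\max(u,a),b)\in\cQ$. Corollary~\ref{Q concentration}(1) gives $\nu_1(\tilde u)\leq a+4\rho$ and $\nu_2(\tilde u)\geq b-4\rho$. Applying Lemma~\ref{fiber} to $\tilde u$ and to $-\tilde u$, we find that
\begin{align*}
f_*\nu_1(\Lambda\tilde u)&\leq\theta_1a+(1-\theta_1)b+C\rho,\\
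f_*\nu_2(\Lambda\tilde u)&\geq\theta_2b+(1-\theta_2)a-C\rho.
\end{align*}
As $d\cdot\Lambda\tilde u\in\cQ$, it follows that $D(f_*\nu_1,f_*\nu_2)\geq d\,(\theta_1+\theta_2-1)(b-a)-C\rho$. Take the supremum over $u$.

For (2), take $v\in\cP$ with $\max_{E_1}v=0$, so that $\nu_1(v)\geq-\rho$. By \eqref{minimal}, we have $v^\sharp<d\rho$ on a set of $f_*\nu_1$-measure at least $1/2$. Hence $f_*\nu_1(v^\sharp)\leq9d\rho$. Since $\max v^\sharp=d\max v$, we obtain
\[
m(f_*\nu_1)\geq d\,\big(\max v-\nu_1(v)\big)-10d\rho.
\]
Take the supremum over $v$.
\end{proof}

\section{Orbits of clusters}
\label{Sec: escape}

In this section we complete Step~3. We assume throughout that $k+d\geq5$. Thus either $d\geq4$, or $d=3$ and $N\geq9$, or $d=2$ and $N\geq8$. In each case
\begin{equation}\label{half}
d\lambda^2>1,\qquad\text{or equivalently}\qquad\beta<1/2.
\end{equation}

\subsection{A numerical lemma}

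\begin{lem}[Escape]\label{escape}
Let $\ell\geq4$, let $D$ be a pseudometric on $\{0,\dots,\ell\}$ with $R=D(0,1)>0$, and let $\theta_0,\dots,\theta_{\ell-1}\in\{1/N,2/N,\dots,1\}$. Set $W_j=\lambda^{-j}\theta_0\cdots\theta_{j-1}$. Suppose that $W_j>1$ for $1\leq j\leq\ell$, and that
\begin{equation}\label{pair}
D(i+1,j+1)\geq d\,(\theta_i+\theta_j-1)\,D(i,j)-\frac R{100}\qquad(0\leq i,j<\ell).
\end{equation}
Then $W_\ell^2\leq C\,D(0,\ell)/R$.
\end{lem}

\begin{proof}
Normalize so that $R=1$. Since $W_1>1$, we have $\theta_0=1$. So \eqref{pair} gives
\[
D(0,j+1)\geq D(1,j+1)-1\geq d\,\theta_jD(0,j)-1.01.
\]
The numbers $x_j=D(0,j)/W_j$ therefore satisfy $x_{j+1}\geq d\lambda x_j-1.01$. We claim that
\begin{equation}\label{start}
x_j\geq\frac{1.1}{d\lambda-1}\qquad\text{for some }j\leq4.
\end{equation}
Granting this, the positive quantity $x_j-1.01/(d\lambda-1)$ grows by a factor of at least $d\lambda$ at each later step, so $(d\lambda)^\ell\leq Cx_\ell$. By \eqref{half} we have $W_\ell\leq\lambda^{-\ell}\leq(d\lambda)^\ell$, and the lemma follows. It remains to prove \eqref{start}.

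\medskip\noindent\textbf{Case $d\geq3$.}
Here $x_1=\lambda$. The product $\lambda(d\lambda-1)$ is at least $3/2$ if $d\geq4$, and at least $40/27$ if $d=3$. So $j=1$ will do.

\medskip\noindent\textbf{Case $d=2$.}
Here $N\geq8$ and $\lambda\geq7/8$. Write $\theta_i=1-e_i/N$ with integers $e_i\geq0$. For $j\leq3$, the geometric mean of $\theta_0,\dots,\theta_j$ exceeds $\lambda$, and hence so does their arithmetic mean. Thus
\[
e_1\leq1,\qquad e_1+e_2\leq2,\qquad e_1+e_2+e_3\leq3.
\]
Applying \eqref{pair} to the pairs $(0,1)$, $(1,2)$ and $(2,3)$ gives
\[
D(3,4)\geq8\,\theta_1(\theta_1+\theta_2-1)(\theta_2+\theta_3-1)-0.07.
\]
If $e_1=0$, the two factors in parentheses are at least $\theta_2$ and $5/8$. If $e_1=1$, they are at least $6\theta_2/7$ and $3/4$. Since $\theta_1\theta_2\geq3/4$, in both cases
\[
D(3,4)\geq5\,\theta_1\theta_2-0.07\geq4.8\,\theta_1\theta_2.
\]
On the other hand,
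\[
D(3,4)\leq W_3x_3+W_4x_4\leq(\lambda^{-3}+\lambda^{-4})\,\theta_1\theta_2\max(x_3,x_4)\leq3.2\,\theta_1\theta_2\max(x_3,x_4).
\]
Therefore $\max(x_3,x_4)\geq1.5\geq1.1/(2\lambda-1)$.
\end{proof}

\subsection{The orbit of a level set}\label{orbit}
By compactness of the family of normalized $\omega$-psh functions, there is a constant $c=c(k)\geq1$ such that $\max\varphi-\int\varphi\,\omega^k\leq c$ for every $\omega$-psh function $\varphi$. Write $M=M(f)$, and suppose that $2c\leq s\leq M/2$. The set
\[
E_0=\{g\geq-s\}
\]
then has $\omega^k$-measure at least $1/2$. Let $\nu_0$ be the normalized restriction of $\omega^k$ to $E_0$. If $v\in\cP$, then $v+g$ is $\omega$-psh, so
\[
\max(v+g)\leq\nu_0(v+g)+2c\leq\nu_0(v)+s.
\]
It follows that $(E_0,\nu_0)$ is a $2s$-cluster of finite depth. For $i\geq0$, put
\[
E_i=f^i(E_0),\qquad\nu_i=f^i_*\nu_0,\qquad s_i=2sd^i,\qquad m_i=m(\nu_i),\qquad m=\inf_{i\geq0}m_i.
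\]
Then $(E_i,\nu_i)$ is an $s_i$-cluster. Testing with $v=-g$ shows that $m_0\geq M/2$. Corollary~\ref{global} gives
\begin{equation}\label{tail}
\mu\{v\leq-a\}\leq\frac{(k+1)m}{a}\qquad(v\in\cP,\ \max v=0,\ a>0).
\end{equation}

We work at the scale $\rho=\eps m$. Here $\eps=\eps(k,d)\in(0,1/4]$ is chosen so small that the error terms $C\rho$ in Proposition~\ref{expansion} are at most $m/200$. For the rest of this subsection, assume that $s_0\leq\rho$, and let $n$ be the largest integer with $s_n\leq\rho$. For $i\leq n$, let $\theta_i$ be the relative multiplicity of $(E_i,\nu_i)$ at scale $\rho$, and put
\[
W_i=\lambda^{-i}\theta_0\cdots\theta_{i-1}.
\]

\begin{lem}\label{deep}
We have $\mu(E_i)\leq Cm/m_i$ for $i\leq n$. Moreover, there is a constant $K=K(k,d)$ such that
\[
m_{i+1}\geq(\theta_i/\lambda)^2\,m_i\qquad\text{whenever }i<n\text{ and }m_i\geq Km.
\]
\end{lem}

\begin{proof}
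Choose $v\in\cP$ with $\max v=0$ and $\nu_i(v)\leq-m_i+\rho$. After replacing $v$ by $\max(v,\nu_i(v))$, we have
\[
-m_i\leq v\leq\max v=0\ \text{ on }\PP^k,\qquad v\leq-m_i+2\rho\leq-m_i/2\ \text{ on }E_i.
\]
The first assertion now follows from \eqref{tail}. The same inequality gives
\[
-\mu(v)=\int_0^{m_i}\mu\{v\leq-a\}\,da\leq\int_0^{m_i}\Big(\frac{(k+1)m}{a}\Big)^{1/2}da\leq C(m\,m_i)^{1/2}.
\]
We have $\max\Lambda v\geq\mu(\Lambda v)=\mu(v)$, while $\nu_{i+1}(\Lambda v)\leq-\theta_im_i+C\rho$ by Lemma~\ref{fiber}. Testing the depth of $\nu_{i+1}$ with $d\cdot\Lambda v$ yields
\[
m_{i+1}\geq d\,\theta_im_i-C(m\,m_i)^{1/2}.
\]
By \eqref{half}, $d\theta_i-(\theta_i/\lambda)^2\geq(d-\lambda^{-2})/N>0$. So the second assertion holds once $K$ is large.
\end{proof}

\begin{prop}\label{balance}
For $0\leq i\leq n$, we have $W_i^2\leq Cm_i/m_0$. Consequently,
\[
W_i^2\,\mu(E_i)\leq Cm/m_0.
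\]
\end{prop}

\begin{proof}
If $m_j\geq Km$ for all $j<i$, then $W_i^2\leq m_i/m_0$ by Lemma~\ref{deep}. Otherwise, let $j<i$ be the first index with $m_j<Km$. The same lemma gives $W_j^2\leq m_j/m_0\leq Km/m_0$. Let $p$ be the last index at which $W$ attains its minimum over $\{0,\dots,i\}$. Then $W_p^2\leq Km/m_0$, and it suffices to prove that
\begin{equation}\label{excursion}
(W_i/W_p)^2\leq Cm_i/m.
\end{equation}

If $i-p<4$, then $W_i/W_p\leq\lambda^{-3}$, and \eqref{excursion} holds because $m_i\geq m$. Suppose that $i-p\geq4$. By the choice of $p$, we have $W_{p+l}/W_p>1$ for $1\leq l\leq i-p$. In particular $\theta_p=1$. Proposition~\ref{expansion}(2) and \eqref{triangle} give
\[
R:=D(\nu_p,\nu_{p+1})\geq m_{p+1}-m_p\geq m_p/2.
\]
Since $m/200\leq R/100$, Proposition~\ref{expansion}(1) shows that Lemma~\ref{escape} applies to the distances between $\nu_p,\dots,\nu_i$. Using \eqref{triangle} again, we conclude that
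\[
(W_i/W_p)^2\leq C\,\frac{D(\nu_p,\nu_i)}{m_p}\leq C\Big(1+\frac{m_i}{m_p}\Big)\leq C\,\frac{m_i}{m}.
\]
This proves the first inequality. The second follows from it and Lemma~\ref{deep}.
\end{proof}

\subsection{Proof of Theorem~B}
We prove the inequality here; optimality is shown in \S\ref{examples}. At the cost of enlarging $C$, we may assume that $2c\leq s\leq M/2$. We keep the notation of \S\ref{orbit}.

Suppose first that $s_0>\rho$, so that $m\leq2s/\eps$. Applying \eqref{tail} to $v=-g-M$ with $a=M/2$ gives $\mu(E_0)\leq Cs/M$, which is enough.

Now suppose that $s_0\leq\rho$. Since $s_i/\rho\leq d^{i-n}$, the Mass Estimate gives
\[
\mu(E_i)\leq\theta_i\,\mu(E_{i+1})+C\,d^{(i-n)/2}\mu(E_{i+1})^{1/2}\qquad(0\leq i<n).
\]
Iterating, we obtain
\[
\mu(E_0)\leq\lambda^nW_n\,\mu(E_n)+C\sum_{i=0}^{n-1}\lambda^i\,d^{(i-n)/2}\,W_i\,\mu(E_{i+1})^{1/2}.
\]
We have $W_i\leq NW_{i+1}$ and $\mu(E_n)\leq\mu(E_n)^{1/2}$. So Proposition~\ref{balance} and \eqref{half} yield
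\[
\mu(E_0)\leq C\Big(\frac m{m_0}\Big)^{1/2}\lambda^n\sum_{i=0}^n\big(\lambda\sqrt d\big)^{i-n}\leq C\Big(\frac m{m_0}\Big)^{\beta}\lambda^n.
\]
By the maximality of $n$, we have $\lambda^n=d^{-n\beta}\leq C(s/m)^\beta$. As $m_0\geq M/2$, it follows that $\mu(E_0)\leq C(s/M)^\beta$. \qed

\section{Weak limits and base loci}
\label{Sec: limits}

In this section $k\geq1$ and $d\geq2$ are arbitrary. The maps $f$ and $f^2$ have the same Green function and equilibrium measure, and $k+d^2\geq5$. So the inequality of Theorem~B holds in all cases with the exponent $\gamma>0$ defined by
\[
d^{-\gamma}=1-d^{-k}\ \text{ if }k+d\geq5,\qquad d^{-\gamma}=(1-d^{-2k})^{1/2}\ \text{ otherwise}.
\]

\subsection{Proof of Theorem~A}
Let $F^{(n)}$ be a homogeneous lift of $f^n$. Put $u_n(x)=\log\|F^{(n)}(z)\|$, where $z$ is a unit vector over $x\in\PP^k$. Then $(f^n)^*\omega=d^n\omega+dd^cu_n$, so the invariance of $T$ shows that $d^ng_f-g_f\circ f^n-u_n$ is constant. Writing $\osc=\max-\min$, we deduce that
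\begin{equation}\label{osc}
(d^n-1)M(f)\leq\osc u_n\leq(d^n+1)M(f).
\end{equation}
Comparing with a point where $g_f=0$, we also get
\begin{equation}\label{lower}
d^ng_f\geq u_n-\max u_n-M(f).
\end{equation}

Now let $f_j$ be as in the theorem, and choose lifts of $f_j^n$ that converge to $\Phi_n$. Since $I_1\neq\varnothing$, the oscillation of $u_1$ tends to infinity along the sequence. By \eqref{osc}, $M(f_j)\to\infty$, and $I_n\neq\varnothing$ for every $n$.

Let $U$ be an open set that is relatively compact in $\PP^k\setminus I_n$. On $U$, the functions $u_n-\max u_n$ are bounded independently of $j$. So \eqref{lower} gives
\[
U\subset\{g_{f_j}\geq-2d^{-n}M(f_j)\}
\]
for large $j$. By Theorem~B,
\[
\mu(U)\leq\liminf_{j\to\infty}\mu_{f_j}(U)\leq Cd^{-n\gamma}.
\]
Exhausting $\PP^k\setminus I_n$ by such sets proves the stated bounds. In particular, $\mu$ is carried by $\bigcup_nI_n$. The last assertion of the theorem is proved next. \qed

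\subsection{Optimality}\label{examples}
Let $P(z)=(z_1^d-z_1,\dots,z_k^d-z_k)$ on $\C^k$. Its zero set $A$ consists of $N$ simple zeros, one of which is the origin. Choose a linear form $L$ that vanishes at no point of $A^*=A\setminus\{0\}$. For a fixed small $\eta>0$, consider
\begin{equation}\label{family}
f_t(z)=\frac{P(z)}{\eta L(z)^2+t}.
\end{equation}
Let $F_t$ be its homogenization in degree $d$. Then $f_t\in\End$ for small $t\neq0$, while the base locus of $F_0$ is the origin of $\C^k$.

Let $B\subset\C^k$ be a closed ball with $A$ in its interior. For $\eta$ and $t$ small and $y\in B$, the equation $P(z)=(\eta L(z)^2+t)\,y$ has a unique solution $z=\tau_{a,t}(y)$ near each $a\in A$. The maps $\tau_{a,t}:B\to B$ are uniform contractions with disjoint images, and they depend continuously on $t$. For $t\neq0$ they are all the inverse branches of $f_t$ on $B$. By equidistribution of the preimages of a generic point \cite{BD, DS}, the measure $\mu_{f_t}$ is the equal-weight Bernoulli measure of this system of contractions.

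At $t=0$, the map $\tau_{0,0}$ is identically zero, and the maps $\tau_a=\tau_{a,0}$ with $a\in A^*$ are inverse branches of $f_0$. Hence
\[
\mu_{f_t}\longrightarrow\mu=\sum_{l\geq0}N^{-l-1}\sum_{a_1,\dots,a_l\in A^*}\delta_{\tau_{a_1}\circ\cdots\circ\tau_{a_l}(0)}.
\]
An atom of level $l$ first reaches the origin after exactly $l$ iterations of $f_0$. So $F_0^n$ vanishes over it if and only if $l<n$. Thus $\Phi_n=F_0^n$, and
\[
\mu(\PP^k\setminus I_n)=\sum_{l\geq n}\frac{(N-1)^l}{N^{l+1}}=\lambda^n.
\]
This is the last assertion of Theorem~A. A larger exponent in Theorem~B would give a faster rate in the proof of Theorem~A, so $\beta$ is optimal as well.

\begin{remark}
For $(k,d)=(1,2)$, take $f_t(z)=t(z+z^{-1})$, a family that also appears in \cite{DF}. The limit $\Phi_2$ has simple base points at $0$ and $\infty$, and it defines the map $\phi(z)=z/(z^2+1)$. Thus $I_{2n}=\phi^{-n}(0)$. DeMarco's formula \cite{DeM} gives $\mu=\sum_{l\geq0}4^{-l-1}(\phi^l)^*(\delta_0+\delta_\infty)$. The set $\phi^{-n}(\infty)$ is disjoint from $I_{2n}$ and has mass at least $2^{-n-2}$, which is not $O(\lambda^{2n})$.
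\end{remark}

\subsection{1-parameter families}
Let $f_t$ be a holomorphic disk in the compactification of $\End$ that meets the boundary only at $t=0$. It defines an endomorphism of the Berkovich projective space over $\C(\!(t)\!)$, where we take $|t|=e^{-1}$. Let $\mu_{\na}$ be its equilibrium measure. For $x\in\PP^k(\C)$, let $B_x$ be the residue class of $x$. These classes are disjoint open subsets of the Berkovich space. Let $I_n$ be the base locus of $\lim_{t\to0}f_t^n$.

\begin{cor}\label{families}
If $I_n$ is finite for infinitely many $n$, then
\[
\lim_{t\to0}\mu_{f_t}=\sum_{x\in\PP^k(\C)}\mu_{\na}(B_x)\,\delta_x.
\]
\end{cor}

\begin{proof}
Let $G=(G_i)$ be a finite tuple of forms of a common degree $r$, with coefficients holomorphic in $t$. The function $|G|=\max|G_i(z)|/\max|z_i|^r$ makes sense both on $\PP^k(\C)$, for each $t$, and on the Berkovich space. By Favre's hybrid convergence theorem \cite[Theorem~B]{Fa}, the distribution of $|G_t|^{1/\log|t|^{-1}}$ under $\mu_{f_t}$ converges weakly to that of $|G|$ under $\mu_{\na}$.

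First take for $G$ a lift of $f_t^n$ with $G_0\neq0$. We have $\osc u_1\geq\log|t|^{-1}-O(1)$, so \eqref{osc} gives $M(f_t)\geq b\log|t|^{-1}$ for small $t$, with $b=1/(d+2)$. By \eqref{lower}, the set $\{|G_t|>|t|^b\}$ lies in $\{g_{f_t}\geq-3d^{-n}M(f_t)\}$ for small $t$. Theorem~B now shows that $\mu_{\na}\{|G|>e^{-b}\}\leq Cd^{-n\gamma}$. When $I_n$ is finite, $\{|G|<1\}=\bigcup_{x\in I_n}B_x$. Letting $n\to\infty$, we find that $\sum_x\mu_{\na}(B_x)=1$.

We finish as Okuyama does in dimension one \cite{Ok2}. Let $\mu$ be any weak limit of $\mu_{f_t}$, and take for $G$ a basis of the complex linear forms vanishing at $x$. Then $B_x=\{|G|<1\}$. For each $a>0$, the sets $\{|G|<|t|^a\}\subset\PP^k(\C)$ shrink to $x$, so $\mu(\{x\})\geq\mu_{\na}\{|G|<e^{-a}\}$. Hence $\mu(\{x\})\geq\mu_{\na}(B_x)$. The right sides sum to one, so these inequalities determine $\mu$.
\end{proof}

\section{Entropy and diffuse mass}
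\label{Sec: entropy}

In this section we prove Theorem~C. We use two published results. The first is due to de Th\'elin \cite{dT} and Dupont \cite[Theorem~C]{Du}: an ergodic measure for $f\in\End$ with entropy greater than $(k-1)\log d$ has only positive Lyapunov exponents. The second is the folding inequality of Liao and Wang \cite{LW}. For a $C^{1+\alpha}$ self-map $S$ of a compact manifold and an invariant probability measure $\sigma$ with exponents $\chi_i$, it states that
\[
h_\sigma(S)\leq H_\sigma(\epsilon\mid S^{-1}\epsilon)-\int\sum_{\chi_i<0}\chi_i\,d\sigma,
\]
where $\epsilon$ is the partition into points.

\subsection{The first dominant iterate}
Let $f_j$, $\nu_j$ and $\nu$ be as in Theorem~C. Pass to a subsequence along which the entropies tend to their upper limit and all the limits $\Phi_n$ exist. Let $\phi_n$ be the rational map defined by $\Phi_n$. Then $f_j^n\to\phi_n$ locally uniformly off $I_n$. Since all entropies are at most $\log N$, we may assume that $\diff(\nu)>0$.

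\begin{lem}\label{return}
Some $\phi_q$ is dominant. If $q$ is the least such index, then the following hold.
\begin{enumerate}
\item There is a hypersurface $H$ such that, for every compact set $K\subset\PP^k\setminus H$ and all large $j$, the sets $f_j^{-i}(K)$ with $0\leq i<q$ are pairwise disjoint.
\item The topological degree of $\phi_q$ is at most $\lambda N^q$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\phi_1,\dots,\phi_{q-1}$ are not dominant. Let $H$ be a hypersurface containing their images and $I_1,\dots,I_{q-1}$. If $K$ is compact and disjoint from $H$, then $f_j^i(K)\cap K=\varnothing$ for $0<i<q$ and large $j$. This gives the disjointness in (1). By invariance, $q\,\nu_j(K)\leq1$ for large $j$, and so $q\diff(\nu)\leq1$. Hence some $\phi_q$ is dominant.

Let $\delta$ be the topological degree of $\phi_q$. The $k$ equations of degree $d^q$ that define a generic fiber have $\delta$ isolated solutions off $I_q$, and they also vanish on the nonempty set $I_q$. Their zero set has at most $N^q$ irreducible components by B\'ezout's inequality. So $\delta<N^q$.

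To prove (2), it now suffices to write $\delta$ as a product of $q$ integers, each at most $N$. Let $\KK$ be the ultrapower of $\C$ along a non-principal ultrafilter on the indices $j$. The bounded sequences give a valuation ring in $\KK$ with residue field $\C$. Equip $L_0=\KK(z_1,\dots,z_k)$ with the Gauss valuation, whose residue field is $\C(z_1,\dots,z_k)$.

The sequence $f_j$ defines an endomorphism $f$ of $\PP^k_\KK$ of degree $d$. Let $L_i=(f^i)^*L_0$, and let $\kappa_i$ be its residue field. Then $[\kappa_i:\kappa_{i+1}]\leq[L_i:L_{i+1}]=N$. The field $L_q$ is generated over $\KK$ by the affine coordinates of $f^q$. Their residues are the affine coordinates of $\phi_q$, which are algebraically independent. So the valuation on $L_q$ is the Gauss valuation in these generators, and $\kappa_q=\phi_q^*\kappa_0$. Therefore $\delta=\prod_{i<q}[\kappa_i:\kappa_{i+1}]$.
\end{proof}

\subsection{Proof of Theorem~C}
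Let $q$ and $H$ be as in Lemma~\ref{return}. Fix $\ell\geq1$ and $\eta>0$, and put $r=q(\ell+1)$. Enlarge $H$ so that, on its complement, $\phi_q^\ell$ is a local biholomorphism and $f_j^{q\ell}\to\phi_q^\ell$ locally uniformly. Choose a compact set $K\subset\PP^k\setminus H$ whose interior has $\nu$-measure greater than $\diff(\nu)-\eta$.

For large $j$, the map $f_j^{q\ell}$ is at most $(\lambda N^q)^\ell$-to-one on $K$. Indeed, these maps are injective on balls of a fixed radius centered in $K$. So distinct points of $K$ in a common fiber stay distinct in the limit, and there they are regular points in a common fiber of $\phi_q^\ell$. It follows that $f_j^r$ is at most $\lambda^\ell N^r$-to-one on each of the disjoint sets $f_j^{-i}(K)$, $0\leq i<q$.

Fix such a $j$, and let $\sigma$ be an ergodic measure for $f_j$. We claim that
\begin{equation}\label{ergodic}
h_\sigma(f_j)\leq\log N+\frac{\ell}{\ell+1}\,\sigma(K)\log\lambda+\frac{\log(q+1)}{r}.
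\end{equation}
The right side is at least $\log(N-1)\geq(k-1)\log d$. So we may assume that $h_\sigma(f_j)>(k-1)\log d$, and then all exponents of $\sigma$ are positive. Consider the partition of $\PP^k$ into the $q$ sets $f_j^{-i}(K)$, each of measure $\sigma(K)$, and the complement of their union. Conditioning on this partition lowers conditional entropy by at most $\log(q+1)$. The folding inequality for $f_j^r$ therefore gives
\[
r\,h_\sigma(f_j)\leq\log(q+1)+q\sigma(K)\log(\lambda^\ell N^r)+\big(1-q\sigma(K)\big)\log N^r,
\]
which is \eqref{ergodic}.

Integrating over the ergodic decomposition, we obtain \eqref{ergodic} for $\sigma=\nu_j$. Letting $j\to\infty$, then $\eta\to0$, and then $\ell\to\infty$, we get
\[
\limsup_{j\to\infty}h_{\nu_j}(f_j)\leq\log N+\diff(\nu)\log\lambda.
\]
This is the inequality of the theorem.

\medskip
We turn to the cases of equality. It suffices to find a degenerating family $f_t$ with invariant measures $\sigma_t$ of entropy $\log(N-1)$ whose limit $\sigma_0$ charges no proper subvariety. Indeed, by Theorem~A, the limit of $b\,\sigma_t+(1-b)\mu_{f_t}$ along a subsequence then has diffuse mass $b$, and entropy is affine.

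For $(k,d)=(1,2)$, take $f_t(z)=e^{2\pi i\alpha}z+tz^2$ with $\alpha$ Diophantine. Rescaling the Siegel disk of $f_1$ produces $f_t$-invariant measures of entropy zero that converge to Haar measure on the unit circle.

In all other cases $N-1>d^{k-1}$. Take the family \eqref{family}, and let $\sigma_t$ be the equal-weight Bernoulli measure of the $N-1$ branches $\tau_{a,t}$, $a\in A^*$. It has entropy $\log(N-1)$, and $\sigma_t\to\sigma_0$. Suppose that $\sigma_0$ charges a proper subvariety, and let $p<k$ be the least dimension of such a subvariety. Among the irreducible subvarieties of dimension $p$, finitely many have maximal mass. Choose one of these, $V$, of least degree, and let $V'$ be the closure of $f_0(V\setminus\{0\})$. We have
\[
\sigma_0(V)=\frac1{N-1}\sum_{a\in A^*}\sigma_0\big(\tau_a^{-1}(V)\big)\qquad\text{and}\qquad\tau_a^{-1}(V)\subset V'.
\]
So $V'$ also has dimension $p$ and maximal mass, and $\sigma_0$-almost every point of $V'$ has $N-1$ distinct preimages in $V$. These points are Zariski dense in $V'$ by the minimality of $p$. B\'ezout's inequality gives $(N-1)\deg V'\leq d^p\deg V$. Since $\deg V'\geq\deg V$, this contradicts $N-1>d^{k-1}$. \qed

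\end{document}
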